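\documentclass{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\K{\mathbb{K}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_2}
\def\A{\mathcal{A}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Ext{\operatorname{Ext}}

\begin{document}
\title{Nonsingular Maps, Octonion Commutators,\\ and Immersions of $\R P^{2^e-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

All bilinear maps below are real, and $\K$ denotes the octonions. A bilinear map $\varPhi$ is \emph{nonsingular} if $\varPhi(a,b)\neq0$ whenever $a\neq0$ and $b\neq0$. The topological study of such maps goes back to Hopf \cite{Hopf}. A nonsingular map $\R^{n+1}\times\R^{n+1}\to\R^m$ restricts to a \emph{biskew} map, that is, a continuous map $S^n\times S^n\to\R^m\setminus\{0\}$ which is odd in each variable. For $m>n+1$, any biskew map yields an immersion of $\R P^n$ in $\R^{m-1}$ \cite{AGJ}. We write $\alpha(n)$ for the number of ones in the binary expansion of $n$, and $\tau(r,s)$ for the number of binary places in which both $r$ and $s$ have a one.

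Nonsingular maps $\K^n\times\K^n\to\K^{2n-1}$ with an octonion commutator as one component are useful because they have many efficient restrictions. They were found for $n=2$ by Lam \cite{Lam67}, for $n=3$ by Adem \cite{Adem}, and for $n=4$ by Dom\'inguez and Lam \cite{DL}. The last of these has type $\R^{32}\times\R^{32}\to\R^{55}$. It misses by one dimension a map of Milgram \cite{Milgram}, which has no commutator component. The case $n=8$ is posed as a problem in \cite{DL}.

Our first result, Theorem \ref{main1}, gives for all odd $r$ and $s$ a nonsingular bilinear map
\[
\K^{r+1}\times\K^{s+1}\to\R^{8(r+s+1)-\tau(r,s)}
\]
with a commutator component. This solves the problem for every even $n$. It also lowers the $55$ of \cite{DL} to $54$, which is optimal. Its restrictions improve Milgram's immersions of $\R P^n$ for $n\equiv9,10,12\pmod{16}$.

It is then natural to ask for the optimal target when both factors are $\R^{2^e}$. Let $\rho$ be the Radon--Hurwitz function, so that $\rho(2^e)=2e+1,\,2e,\,2e,\,2e+2$ for $e\equiv0,1,2,3\pmod 4$. James \cite{James} proved that, for $e\geq4$, the immersion dimension of $\R P^{2^e-1}$ is at least $2^{e+1}-\rho(2^e)-1$. Gitler and Mahowald announced that this bound is attained, but Crabb and Steer found a mistake in the argument; see \cite[Section 1]{DDGM}. The best immersions we know of are in dimension $2^{e+1}-20$ for $e\geq10$, by Davis and Mahowald \cite{DM}, and in dimension $2^{e+1}-e-7$ for $e\geq7$, by Davis, Dula, Gonz\'alez and Mahowald \cite{DDGM}. The gap between these and the bound of James grows like $e$.

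Our second result, Theorem \ref{main2}, shows that \emph{the bound of James is attained for $e\equiv0,1\pmod4$, and is within one of the truth for $e\equiv2,3\pmod 4$.} The immersions are new for every $e\geq11$. They come from biskew maps, which we do not claim to be bilinear.

Sections \ref{oct}--\ref{bil} treat the first result and Sections \ref{fam}--\ref{imm} the second. The two parts are independent. Adams resolutions and the passage to quaternionic projective space are established tools for immersions, as in \cite{DM,DDGM}. That a twisted family of projective spaces forces divisibility on the fibre is familiar from the period--index problem \cite{AW}. Here we use such a family to raise the Adams filtration of the obstruction.

\section{Inner products and commutators in $\K$}\label{oct}

We need the following standard facts, in which $a,b,c\in\K$ are arbitrary and $p,q$ are imaginary.
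\begin{enumerate}
\item $\langle\overline ab,c\rangle=\langle b,ac\rangle$.
\item $\langle ap,b\rangle=-\langle a,bp\rangle$. In particular $\langle ap,a\rangle=0$.
\item $[a,b]=ab-ba$ depends only on $\Im a$ and $\Im b$, and $[p,q]=2\Im(pq)$ is orthogonal to $p$ and $q$.
\end{enumerate}

\begin{lemma}\label{identity}
Let $a_0,a_1,b_0,b_1\in\K$ and $z\in\R$. Put $x=\Re a_0$, $y=\Re b_0$, $u=ya_0-xb_0$ and $v=ya_1-xb_1$. Then $u$ is imaginary, and
\begin{gather}
\Im(a_0\overline{b_0})=u-\tfrac12[a_0,b_0],\label{id1}\\
\langle a_0\overline{b_0}+z\,\overline{b_1}a_1,\,u\rangle+z\,\langle a_1b_0-b_1a_0,\,v\rangle=|u|^2+z|v|^2.\label{id2}
\end{gather}
\end{lemma}

\begin{proof}
Write $a_0=x+p$ and $b_0=y+q$, so that $u=yp-xq$. Expanding $(x+p)(y-q)$ gives (\ref{id1}), and fact 3 then gives $\langle a_0\overline{b_0},u\rangle=|u|^2$. Next, $a_1b_0-b_1a_0=v+a_1q-b_1p$. By facts 2 and 1,
\[
\langle a_1q-b_1p,v\rangle=x\langle a_1,b_1q\rangle-y\langle a_1,b_1p\rangle=-\langle a_1,b_1u\rangle=-\langle\overline{b_1}a_1,u\rangle .
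\]
These equalities add up to (\ref{id2}).
\end{proof}

\section{Proportional polynomials}\label{prop}

For a Euclidean space $E$, let $E_r$ be the space of polynomials of degree at most $r$ in a variable $z$ with coefficients in $E$. Two nonzero polynomials $a,b$ are \emph{proportional} if $a=tb$ for a rational function $t\in\R(z)$. The next lemma is a polynomial form of the binary recursion behind the maps of Milgram \cite{Milgram} and Lam \cite{Lam68}.

\begin{lemma}\label{mu}
For all $E$ and all $r,s\geq0$ there is a bilinear map $\mu:E_r\times E_s\to\R^{r+s+1-\tau(r,s)}$ which is nonzero on every proportional pair.
\end{lemma}

\begin{proof}
Use induction on $r+s$, starting with the inner product for $r=s=0$. Write $a=a_+(z^2)+za_-(z^2)$ and put $\hat a=(a_+,a_-)\in(E\oplus E)_{\lfloor r/2\rfloor}$. Define $\hat b$ in the same way. Let $\mu(a,b)$ consist of $\mu(\hat a,\hat b)$ together with the coefficients of the odd powers of $z$ in $\langle a(z),b(-z)\rangle$. The number of components is
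\[
\lfloor r/2\rfloor+\lfloor s/2\rfloor+1-\tau(\lfloor r/2\rfloor,\lfloor s/2\rfloor)+\lceil(r+s)/2\rceil=r+s+1-\tau(r,s).
\]
If $a=tb\neq0$, then $\langle a(z),b(-z)\rangle=t(z)\langle b(z),b(-z)\rangle$. The last factor is even, and its leading coefficient is nonzero. So if the odd coefficients vanish, $t$ is a function of $z^2$. Then $\hat a$ and $\hat b$ are proportional, and $\mu(\hat a,\hat b)\neq0$.
\end{proof}

\section{The nonsingular bilinear map $\varPhi$ and its restrictions}\label{bil}

Let $r=2h+1$, $s=2k+1$ and $\ell=h+k+1$. Regard an element of $\K^{r+1}$ as a pair $a=(a_0,a_1)$ of octonion polynomials of degree at most $h$ in the central variable $z$. Likewise regard an element of $\K^{s+1}$ as a pair $b=(b_0,b_1)$ of degree at most $k$. Put
\[
\varPi_0(a,b)=a_0\overline{b_0}+z\,\overline{b_1}a_1,\qquad \varPi_1(a,b)=a_1b_0-b_1a_0 .
\]
These have degrees at most $\ell$ and $\ell-1$. They are the components of a Cayley--Dickson product, the formula underlying \cite{Lam67}. With $\mu$ given by Lemma \ref{mu} for $E=\K^2$ and degrees $h,k$, define
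\[
\varPhi(a,b)=\Big([a_0(0),b_0(0)],\ \ \varPi_1(a,b),\ \ \big(\Im\varPi_0(a,b)(i)\big)_{i=1}^{\ell},\ \ \mu(a,b)\Big).
\]
Since $\tau(r,s)=\tau(h,k)+1$, the number of real components is
\[
7+8\ell+7\ell+\ell-\tau(h,k)=8(r+s+1)-\tau(r,s).
\]

\begin{theorem}\label{main1}
For all odd $r,s\geq1$ the bilinear map
\[
\varPhi:\K^{r+1}\times\K^{s+1}\to\Im\K\oplus\R^{8(r+s)+1-\tau(r,s)},
\]
whose first component is the commutator of the first octonion coordinates, is nonsingular.
\end{theorem}

\begin{proof}
Suppose that $\varPhi(a,b)=0$ with $a\neq0$ and $b\neq0$. Consider the polynomial
\[
u=(\Re b_0)a_0-(\Re a_0)b_0,
\]
of degree at most $\ell-1$. At $z=1,\dots,\ell$ the left side of (\ref{id2}) vanishes, so $u$ vanishes at these $\ell$ points. Hence $u=0$. Now (\ref{id1}) at $z=0$ and the vanishing of the commutator give $\Im\varPi_0(a,b)(0)=0$. Thus $\Im\varPi_0(a,b)$ has $\ell+1$ zeros, and $g=\varPi_0(a,b)$ is a real polynomial.

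Put $\Delta=\varPi_0(b,b)=|b_0|^2+z|b_1|^2$, a nonzero real polynomial, and put $c=\Delta a-gb$. Both $\varPi_0$ and $\varPi_1$ are $\R[z]$-bilinear, and $\varPi_1(b,b)=0$. Therefore $\varPi_0(c,b)=\varPi_1(c,b)=0$, that is,
\[
c_0\overline{b_0}=-z\,\overline{b_1}c_1,\qquad c_1b_0=b_1c_0 .
\]
Degrees add under multiplication in $\K[z]$. If one of $b_0,b_1,c_0,c_1$ is zero, these equations and $b\neq0$ force $c=0$. If none is zero, comparing degrees gives $2(\deg c_0-\deg c_1)=1$, which is absurd. So $c=0$, and $a$ and $b$ are proportional. This contradicts $\mu(a,b)=0$.
\end{proof}

For $r=s=7$ we get a map $\K^8\times\K^8\to\Im\K\oplus\R^{110}\subset\K^{15}$, as requested in \cite{DL}. For $r=s=3$ we get $\R^{32}\times\R^{32}\to\R^{54}$. This cannot be improved, because $\R P^{31}$ does not immerse in $\R^{52}$ \cite{James}.

As in \cite{Adem,DL}, further maps arise by confining $a_0(0)$ and $b_0(0)$ to subspaces of $\K$. Let $D\subset\H$ be the span of $1,i,j$. In the table below, $p$ and $q$ are the dimensions of the two subspaces, and their commutators lie in a space of dimension $t$. This follows from $[\H,\H^\perp]\subset\H^\perp$ and $[\H^\perp,\H^\perp]\subset\Im\H$.
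\[
\begin{array}{|c|c|c|c|c|c|c|c|c|}
\hline
a_0(0)&\K&\K&D\oplus\H^\perp&\R\oplus\H^\perp&D&\C&\C&\R\\
b_0(0)&\K&\C&D&\R\oplus\H^\perp&D&\C\oplus\H^\perp&\C&\K\\
\hline
p&8&8&7&5&3&2&2&1\\
q&8&2&3&5&3&6&2&8\\
t&7&6&5&3&1&4&0&0\\
\hline
\end{array}
\]

\begin{proposition}\label{restr}
For odd $r,s$ and each column of the table, $\varPhi$ restricts to a nonsingular bilinear map $\R^{8r+p}\times\R^{8s+q}\to\R^{8(r+s)+1+t-\tau(r,s)}$.
\end{proposition}

For $r=s=3$ this lowers the target dimension of all eight maps tabulated in \cite{DL}. One example is $\R^{29}\times\R^{29}\to\R^{50}$. Taking $r=s$ and $p=q=2,3,5$ gives the following.

\begin{corollary}
For $n\equiv9,10,12\pmod{16}$, $\R P^n$ immerses in Euclidean space of dimension $2n-\alpha(n)-1$, $2n-\alpha(n)-2$, $2n-\alpha(n)-4$ respectively.
\end{corollary}

Milgram's maps give $2n-\alpha(n)$ in all three cases. For small $\alpha(n)$, obstruction theory often does better than either.

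\section{A twisted family of quaternionic projective spaces}\label{fam}

From now on $e\geq4$, the integer $N=4n$ is a positive multiple of $2^e$, and $f=e-2$. Cohomology has coefficients in $\F$ unless stated otherwise.

Let $\widetilde\Gamma\subset O(2^f)$ be the $f$-fold tensor power of the dihedral group $D_8\subset O(2)$. It is a central extension of $\Gamma=(\Z/2)^{2f}$ by $\{\pm1\}$, with class
\[
\beta=x_1y_1+\dots+x_fy_f\ \in\ R=H^*(B\Gamma)=\F[x_1,y_1,\dots,x_f,y_f].
\]
As $2^f$ divides $n$, the group $\widetilde\Gamma$ acts on $\R^n$ by a multiple of this representation. Its induced action on $\H^n$ commutes with scalar multiplication by $S^3$. Put $G=S^3/\{\pm1\}=SO(3)$. Then $G\times\Gamma$ acts on $P=\R P^{N-1}$, and $G$ acts freely with quotient $M=\H P^{n-1}$. We study the bundle
\[
M\to T=M\times_\Gamma E\Gamma\to B\Gamma ,\qquad H^*(M)=\F[p]/(p^n),\quad \deg p=4 .
\]

\begin{lemma}\label{ss}
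In the Serre spectral sequence of this bundle, $d_5p=t_0$ for some nonzero $t_0\in R$. For $3\leq j\leq e$ and $r=2^{j-1}+2$, the page $E_r$ vanishes in fibre degrees above $N-2^j$.
\end{lemma}

\begin{proof}
First consider $BS^3\to BG\to K(\Z/2,2)$. The cohomology of the base is $\F[\theta_0,\theta_1,\dots]$, where $\theta_0$ is the fundamental class and $\theta_{k+1}=Sq^{2^k}\theta_k$. In $H^*(BG)=\F[w_2,w_3]$, the classes $\theta_0,\theta_1$ become $w_2,w_3$, and $\theta_k$ becomes some polynomial $g_k(w_2,w_3)$. The classes $\theta_{i+2}+g_{i+2}(\theta_0,\theta_1)$, for $i\geq0$, are polynomial generators which must be killed. By induction on $i$, the only possibility is that the $i$th of them is the transgression of $p^{2^i}$.

The central extension of $G\times\Gamma$ that acts on $\H^n$ has class $w_2+\beta$. Hence $T\to B\Gamma$ maps to the fibration above, by $\beta$ on the base and by $M\subset BS^3$ on the fibre. So in our spectral sequence $p^{2^i}$ transgresses to
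\[
t_i=\theta_{i+2}(\beta)+g_{i+2}(\beta,Sq^1\beta).
\]

We claim that $t_0,\dots,t_{f-1}$ is a regular sequence in $R$. Quillen \cite[Theorem 2.1]{Quillen} proved the following. If $\phi$ is a quadratic form over $\F$, and the largest subspaces on which it vanishes have codimension $h$, then $\theta_0(\phi),\dots,\theta_{h-1}(\phi)$ is a regular sequence. Restriction to the Klein four-group in $G$ makes $R[u,v]$ a free module over $R[w_2,w_3]$, with $w_2=u^2+uv+v^2$. For $\phi=\beta+u^2+uv+v^2$ we have $h=f+2$. Thus the elements
\[
\theta_k(\beta+w_2)=\theta_k(\beta)+g_k(w_2,w_3),\qquad 0\leq k\leq f+1,
\]
form a regular sequence in $R[w_2,w_3]$. The quotient by the first two is $R$, and there the others become $t_0,\dots,t_{f-1}$. This proves the claim.

By regularity and induction on $j$, the page in question is
\[
R/(t_0,\dots,t_{j-3})\otimes\F[p^{2^{j-2}}]/(p^n).
\]
Its top fibre degree is $N-2^j$.
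\end{proof}

Give $B\Gamma=(\R P^\infty)^{2f}$ the product cell structure, whose cells are dual to the monomials of $R$. For $j\geq3$ put $q_j=2^{j-1}+j-7$. Thus $q_3=0$, $q_4=5$ and $q_{j+1}=q_j+2^{j-1}+1$.

For $j\neq4$, let $B_j$ be the $q_j$-skeleton of $B\Gamma$ and put $\kappa_j=2^j-q_j$. Let $B_4$ be the $4$-skeleton together with a single $5$-cell on which $t_0$ is nonzero, and put $\kappa_4=12$. Write $T_j$ for the part of $T$ over $B_j$, so that $M=T_3\subset T_4\subset\cdots$.

\begin{lemma}\label{zero}
For $3\leq j\leq e$, the restriction $H^i(T_{j+1})\to H^i(T_j)$ is zero for all $i>N-\kappa_j$.
\end{lemma}

\begin{proof}
For $j=3$ the only class to consider is $p^{n-1}\in H^*(M)$. It does not extend to $T_4$, because $d_5p^{n-1}=t_0p^{n-2}$ is nonzero over $B_4$.

Let $j\geq4$, $r=2^{j-1}+2$ and $y\in H^i(T_{j+1})$. Suppose that $y$ vanishes over the $(k-1)$-skeleton, where $k\leq q_j$. Since $k+r-1\leq q_{j+1}$, the class $y$ determines an element of $E_r^{k,i-k}$. If that element is zero, then $y$ vanishes over the $k$-skeleton. By Lemma \ref{ss} and induction on $k$, it follows that $y$ vanishes over the $k$-skeleton whenever $k\leq q_j$ and $i>N-2^j+k$.

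This settles every case except $j=4$, $i=N-11$. In that case $y$ vanishes over the $4$-skeleton. Its restriction to $T_4$ therefore lies in the term $E_\infty^{5,N-16}$ of the spectral sequence over $B_4$. The corresponding $E_2$-term is spanned by $t_0p^{n-4}=d_5p^{n-3}$, so the restriction is zero.
\end{proof}

\section{Two Adams towers}\label{towers}

In this section spectra are localized at $2$, $S$ is the sphere spectrum, and $\A$ is the Steenrod algebra. A spectrum is \emph{$k$-connective} if its homotopy groups vanish below dimension $k$. Define $U(s)$ and $U'(s)$ for $s\geq0$ by
\[
\begin{array}{|c|c|c|c|c|}
\hline
s&4k&4k+1&4k+2&4k+3\\
\hline
U(s)&8k-1&8k+1&8k+2&8k+3\\
U'(s)&8k&8k+1&8k+2&8k+4\\
\hline
\end{array}
\]
We use two vanishing theorems of Adams \cite{Adams}.
\begin{enumerate}
\item[(a)] $\Ext_\A^{s,t}(\F,\F)=0$ for $0<t-s<U(s)$.
\item[(b)] If an $\A$-module $L$ is zero below degree $l$ and is free over the exterior algebra on $Sq^1$, then $\Ext_\A^{s,t}(L,\F)=0$ for $t-s<l+U'(s)$.
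\end{enumerate}

Let $S_1$ be the fibre of $S\to H\Z$, and let $\cdots\to S_3\to S_2\to S_1$ be its minimal Adams tower. For $s\geq1$, the cofibre $K_s$ of $S_{s+1}\to S_s$ is a product of suspensions of $H\F$. Its homotopy is $\pi_iK_s=\Ext_\A^{s,s+i}(\F,\F)$ for $i>0$, and zero for $i\leq0$. By (a), both $K_s$ and $S_s$ are $U(s)$-connective.

Let $Q=S^0\cup_\eta e^2\cup_2e^3$ be the cone on an extension $\bar\eta:S^1\cup_2e^2\to S^0$ of the Hopf map.

\begin{lemma}\label{Q1}
For $s\geq2$ the composite $S_s\to S\to Q$ factors through a spectrum $Q_s$ which is $(U(s+3)-4)$-connective.
\end{lemma}

\begin{proof}
The map $S\to H\Z$ extends over $Q$. Let $Q_1$ be the fibre of $Q\to H\Z$, and let $\{Q_s\}$ be its minimal Adams tower. The map $S_1\to Q_1$ lifts to maps $S_s\to Q_s$.

The classes $1,Sq^2,Sq^3$ of $H^*(H\Z)=\A/\A Sq^1$ map to a basis of $H^*(Q)$. So $H^*(\Sigma Q_1)$ is the part $I$ of $\A/\A Sq^1$ in degrees at least $4$. The map $H^*(H\Z)\to H^*(Q)$ is an isomorphism on $Sq^1$-homology, so $I$ satisfies the freeness hypothesis of (b).

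Through degree $6$, a basis of $I$ is
\[
Sq^4,\qquad Sq^5=Sq^1Sq^4,\qquad Sq^6=Sq^2Sq^4,\qquad Sq^4Sq^2 .
\]
Hence the kernel $H^*(\Sigma^2Q_2)$ of the minimal free cover of $I$ is zero below degree $7$. It also satisfies the freeness hypothesis. Applying (b) to both modules shows that $Q_s$ is $k$-connective for
\[
k=\max\{3+U'(s-1),\ 5+U'(s-2)\}=U(s+3)-4. \qedhere
\]
\end{proof}

\begin{lemma}\label{Q2}
Every stable map $\gamma:S^3\to\R P^7_+$ extends over $\Sigma^3Q$.
\end{lemma}

\begin{proof}
We must show that $\gamma\bar\eta=0$. The stable stems $\pi_4$ and $\pi_5$ vanish, and by Liulevicius \cite{Liu} we have $\pi_4^s(\R P^7)=\Z/2$ and $\pi_5^s(\R P^7)=0$. It therefore suffices to show that $\gamma\eta=0$ for $\gamma\in\pi_3^s(\R P^7)$.

Let $x$ generate $H^1(\R P^7)$. On the cone of $S^4\xrightarrow{\nu}S^1\subset\R P^7$ we have $Sq^4x\neq0$, so this map is the nonzero element of $\pi_4^s$. The cone of $\gamma\eta$ is the union of $\R P^7$ and $S^3\cup_\eta e^5$ along $S^3$. There $Sq^4x$ restricts to zero on both pieces, so it is zero. Thus $\gamma\eta=0$.
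\end{proof}

\section{Biskew maps and the immersion dimension of $\R P^{2^e-1}$}\label{imm}

\begin{theorem}\label{main2}
Let $e\geq4$ and let $N$ be a positive multiple of $2^e$. Put $d=U(e+1)$, so that
\[
d=2e+1,\quad 2e,\quad 2e-1,\quad 2e+1\qquad\text{for}\quad e\equiv0,1,2,3\pmod4 .
\]
Then there is a biskew map $S^{N-1}\times S^{N-1}\to\R^{2N-d}\setminus\{0\}$. Consequently $\R P^{N-1}$ immerses in $\R^{2N-d-1}$.
\end{theorem}

\begin{proof}
Put $m=2N-d$ and $X=P\times P$. Let $\lambda$ be the tensor product of the two Hopf line bundles on $X$. A biskew map is the same as a nowhere zero section of $m\lambda$.

For a vector bundle $V$ over a finite complex $Y$, the stable cohomotopy Euler class is the map of spectra $Y^{-V}\to Y_+\to S$. When $\dim Y<2\operatorname{rank}V-2$, it is the only obstruction to a nowhere zero section \cite[Section 2]{Crabb}. This range includes $m\lambda$ over $X$. The Euler class of $m\lambda$ vanishes on the double cover $S(\lambda)$, so by transfer it is annihilated by a power of $2$. We may therefore localize at $2$.

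Let $G\times\Gamma$ act diagonally on $X$. The bundle $\lambda$ is equivariant. Let $\mathfrak g$ be the adjoint representation of $G$, and put
\[
W=\mathfrak g^{\,n/2}\oplus\R^{m-3n/2},\qquad V=W\otimes\lambda,\qquad Z=X/G .
\]
Then $V$ descends to $Z\times_\Gamma E\Gamma$, and its pullback to $X$ is $m\lambda$. Let $Z_j$ be the part of $Z\times_\Gamma E\Gamma$ over $B_j$, so that $Z_3=Z$.

The first projection makes $Z_j$ an $\R P^{N-1}$-bundle over $T_j$, with $\lambda$ restricting to the Hopf bundle on each fibre. So $H^*(Z_j)$ is free over $H^*(T_j)$ on the powers $w_1(\lambda)^k$ with $k<N$. By Lemma \ref{zero}, the restriction $H^i(Z_{j+1})\to H^i(Z_j)$ is zero for $i\geq2N-\kappa_j$.

We also have $d-U(e-j)\leq\kappa_j$ for $3\leq j\leq e$. For $j=3$ both sides equal $8$. For $j=4$ the left side is $8+U(e-3)-U(e-4)\leq12$. For $j\geq5$, the bounds $2s-3\leq U(s)\leq2s-1$ show that it is at most $2j+4\leq2^{j-1}-j+7$. Consequently
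\begin{equation}\label{key}
H^i(Z_{j+1})\to H^i(Z_j)\ \text{ is zero for }\ i\geq m+U(e-j),\qquad 3\leq j\leq e .
\end{equation}

\medskip
\emph{Step 1. The Euler class $Z^{-V}\to S$ lifts to $S_f$.}

Write $V=V'\oplus\lambda$. Since $U(0)=-1$, the case $j=e$ of (\ref{key}) shows that $w_{m-1}(V')$ vanishes on $Z_e$. The twisted integral Euler class of $\lambda$ is the twisted Bockstein of $1$. Hence that of $V$ is, up to sign, the twisted Bockstein of $w_{m-1}(V')$, and it vanishes on $Z_e$. This says that $Z_e^{-V}\to S$ lifts to $S_1$.

Suppose that $3\leq j<e$ and that we have a lift $Z_{j+1}^{-V}\to S_{e-j}$. Its composite with $S_{e-j}\to K_{e-j}$ corresponds, by the Thom isomorphism, to a collection of classes in $H^i(Z_{j+1})$ with $i\geq m+U(e-j)$. By (\ref{key}) they all vanish on $Z_j$. So the restriction of the lift to $Z_j^{-V}$ lifts further to $S_{e-j+1}$. Descending to $j=3$ gives the required map $Z^{-V}\to S_{e-2}=S_f$.

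\medskip
\emph{Step 2. The pullback of the Euler class to $X$ is zero.}

By Atiyah duality \cite{Atiyah}, the lift from Step 1 is an element $c\in\pi_0(Z^{V-TZ}\wedge S_f)$. Pullback to $X$ corresponds to the transfer $Z^{V-TZ}\to X^{V-TX}$ of the principal $G$-bundle $X\to Z$.

Let $L$ be the Hopf $4$-plane bundle over $M$, and regard $W$ as a bundle over $M$. Then $Z$ is the real projective bundle of $nL$, and $\lambda$ is its tautological line bundle. Therefore
\[
V-TZ=\omega-TM,\qquad\text{where }\ \omega=(W-nL)\otimes\lambda+\R .
\]
The first projection and $\lambda$ define $(N-1)$-connected maps $Z\to M\times\R P^\infty$ and $X\to P\times\R P^\infty$, which form a map of principal $G$-bundles. Since $d<N$, the induced maps of Thom spectra are isomorphisms on $\pi_0$. We may thus replace the transfer by
\[
\operatorname{tr}:\ Y_M=(M\times\R P^\infty)^{\omega-TM}\longrightarrow Y_P=(P\times\R P^\infty)^{\omega-TP},
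\]
and $c$ by its image in $\pi_0(Y_M\wedge S_f)$.

Put $F=(\R P^\infty)^{(m-N)\lambda+\R}$. The part of $Y_M$ over a point of $M$ is $S^{4-N}\wedge F$, which is $(5-d)$-connective. The remaining cells of $Y_M$ have dimension at least $9-d$. Since $d=8+U(f-1)$, we have $9-d+U(f)\geq1$. Hence $c$ is the image of an element
\[
c'\in\pi_0(S^{4-N}\wedge F\wedge S_f).
\]

Now consider $S^4=\H P^1\subset M$, whose preimage in $P$ is $\R P^7$. Over $S^4$ the virtual bundle $W-nL$ is stably trivial, because $p_1(\mathfrak g)=2p_1(L)$; this is the reason for our choice of $W$. Over $\R P^7$ the bundle $TP$ is stably trivial, because $8$ divides $N$. So over $S^4$ the map $\operatorname{tr}$ is the smash product of the identity of $F$ with a map
\[
(S^4)^{-TM}\to(\R P^7)^{-TP}\simeq\Sigma^{1-N}\R P^7_+ .
\]
On the bottom cell $S^{4-N}$, this map is a desuspension of some $\gamma\in\pi_3^s(\R P^7_+)$. By Lemma \ref{Q2}, the restriction of $\operatorname{tr}$ to $S^{4-N}\wedge F$ factors through $S^{4-N}\wedge F\wedge Q$.

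The Euler class of $m\lambda$ is the image of $c'$ under
\[
S^{4-N}\wedge F\wedge S_f\to S^{4-N}\wedge F\to S^{4-N}\wedge F\wedge Q\to Y_P .
\]
By Lemma \ref{Q1}, this composite factors through $S^{4-N}\wedge F\wedge Q_f$. That spectrum is $k$-connective for
\[
k=(5-d)+\big(U(e+1)-4\big)=1 .
\]
Its $\pi_0$ vanishes, so the Euler class is zero.
\end{proof}

Taking $N=2^e$ and comparing with the bound of James gives the result announced in the introduction.

\begin{corollary}
For $e\geq4$, the least dimension of a Euclidean space in which $\R P^{2^e-1}$ immerses is as follows.
\[
\begin{array}{|c|c|}
\hline
e\bmod4&\text{immersion dimension}\\
\hline
0&2^{e+1}-2e-2\\
1&2^{e+1}-2e-1\\
2&2^{e+1}-2e-1\ \text{ or }\ 2^{e+1}-2e\\
3&2^{e+1}-2e-3\ \text{ or }\ 2^{e+1}-2e-2\\
\hline
\end{array}
\]
\end{corollary}

\begin{remark}
For $e=7,8,9,10$ we recover exactly the immersions of \cite{DM}. For $e=12$ we find that $\R P^{4095}$ has immersion dimension $8166$, where \cite{DM} gives the upper bound $8172$.
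\end{remark}

Three questions are left open. The first is the last dimension for $e\equiv2,3\pmod4$. The number $\rho(2^e)$ equals $U'(e+1)$, so the remaining gap is exactly the difference between the two vanishing lines of Adams. The second is whether the maps of Theorem \ref{main2} can be chosen bilinear. For $N=16$ and $N=32$ they can, by Theorem \ref{main1}. The third concerns even $r$ or $s$. If a nonsingular map $\K^{r+1}\times\K^{s+1}\to\K^{r+s+1}$ has a commutator component, it restricts to a nonsingular map $\R^{8r+1}\times\R^{8s+8}\to\R^{8r+8s}$, and Hopf's condition \cite{Hopf} forces $\binom{r+s}{r}$ to be even. Is this condition also sufficient?

\end{document}
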